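\documentclass[draftclsnofoot,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Hardness of Soft-Decision ML Decoding for Every Good Binary Linear Code Via Universal Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weighted min-sum (WMS) decoding and linear-programming (LP) decoding can certify that their output is a maximum-likelihood (ML) codeword, but they do so only for some received vectors. It is natural to hope that a better decoder, or a better code, would remove this limitation. This paper gives an obstruction that applies to every asymptotically good binary linear code. We prove that, for an absolute constant $c>0$, every code of large dimension $k$ and relative distance at least $k^{-c}$ can be shortened and punctured into every code of dimension at most $(\log_2 k)^2/2000$ and length at most $k^{1/20}$.

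It follows that, for every asymptotically good family, an LP that performs exact ML decoding at block length $n$ needs $n^{\Omega(\log n)}$ inequalities. Under the non-uniform exponential-time hypothesis, any soft-decision ML decoder needs $n^{\Omega(\log n)}$ bit operations, even after unlimited preprocessing of the code. These bounds apply, in particular, to typical regular LDPC codes with bit degree at least three.
\end{abstract}

\section{Introduction}

Maximum-likelihood (ML) decoding of binary linear codes has been known to be NP-hard since 1978 \cite{BMT}, and it remains hard when the decoder may preprocess the code \cite{BN}. Later reductions cover more structured classes, such as Reed--Solomon codes over very large fields \cite{GV} and low-density parity-check (LDPC) codes with regular bit degree \cite{XH}. In all of these results, the reduction selects the code. In a communication system the designer selects it, and the possibility has remained that some family with positive rate and linear minimum distance has a polynomial-time ML decoder.

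The closest that efficient decoders have come is to provide an ML certificate for some received vectors. Frey and Koetter obtained one for attenuated max-product decoding \cite{FK}. The linear-programming (LP) decoder of Feldman \emph{et al.} gives one whenever its optimum is integral \cite{FWK}, and Arora \emph{et al.} derived one from local optimality \cite{ADS}. Jian and Pfister studied weighted min-sum (WMS) decoding of $(d_v,d_c)$-regular LDPC codes \cite{JP}. They proved that it converges for weights $\beta<\frac{1}{d_v-1}$ and that a consistent limit is the ML codeword, and they extended the certificate to $\beta=\frac{1}{d_v-1}$. They also gave examples where larger weights return a non-ML codeword, and asked how far the guarantees can be extended. Certificates of this kind can be available with high probability at all rates below capacity \cite{FS}, but each of these decoders abstains on some inputs. Limitations are known for particular ways of strengthening the LP on particular ensembles \cite{BA,GL}. The question behind this work is whether \emph{any} good code has an efficient decoder that never abstains.

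The codes with known polynomial-time ML decoders, such as cycle codes and codes with small trellises, are asymptotically bad. Kashyap placed several such families in a common framework based on minors, which are the codes obtained by shortening and puncturing \cite{Kashyap}. Answering a question raised there, Nelson and van Zwam showed that an asymptotically good binary family contains every fixed binary code as a minor \cite{NvZ}. This is the closest earlier result. Its proof rests on the matroid structure theory of Geelen, Gerards and Whittle \cite{GGW} and gives no useful bound on the size of the minor. Davies \emph{et al.} later gave a direct argument that large girth forces a graphic or cographic clique minor \cite{Davies}. For decoding complexity, size is the whole issue: a minor of dimension $O(\log n)$ can be decoded by exhaustive search in polynomial time.

This paper passes that logarithmic size. We show that every binary linear code of large dimension $k$ and relative distance at least $k^{-c}$ contains all codes of dimension $(\log k)^2/2000$ and length $k^{1/20}$ as minors. No other property of the code is used. We deduce an unconditional lower bound of $k^{\Omega(\log k)}$ on the size of any exact LP decoder. We also show that an ML decoder, or a certificate that is always available, can be converted into a circuit for satisfiability on $\Omega(\log^2k)$ variables. To our knowledge, these are the first superpolynomial lower bounds that hold for all asymptotically good binary linear codes. They concern soft-decision decoding in the worst case, and they are quasi-polynomial, so they fall short of NP-hardness.

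The proof first finds a minor whose parity-check columns form a small-bias set in the sense of Naor and Naor \cite{NN}. It then adds prescribed codewords to this minor one at a time. The first part passes from large Fourier coefficients to additive quadruples and then to a subspace. This is a standard route in additive combinatorics, used for example in the approximate-duality argument of Ben-Sasson \emph{et al.} \cite{BLR}. What makes it effective here is a greedy puncturing that opens a gap in the Fourier spectrum.

Section \ref{sec:bg} sets up ML certificates, minors and bias. The theorem on minors is proved in Section \ref{sec:minors}, and its consequences for decoding are derived in Section \ref{sec:dec}. Section \ref{sec:concl} lists open problems. The proofs of two supporting lemmas are in the appendices.

\section{Background}\label{sec:bg}

\subsection{ML Decoding and ML Certificates}

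Logarithms are to base two. A \emph{code} is a subspace $\C\subseteq\F^n$ of dimension $k$ and minimum distance $d$, and its \emph{relative distance} is $d/n$. A family of codes with unbounded length is \emph{asymptotically good} if $k/n$ and $d/n$ are bounded below by positive constants. Given a vector $\gamma\in\mathbb{R}^n$ of log-likelihood ratios (LLRs), an \emph{ML codeword} is a minimizer of
\[
\langle\gamma,x\rangle=\sum_{i=1}^n\gamma_ix_i
\]
over $x\in\C$, where the bits are read as the real numbers $0$ and $1$.

A codeword $x$ is ML for $\gamma$ exactly when the all-zeros word is ML after the signs of $\gamma$ are reversed on the support of $x$. Thus, it is enough to certify the all-zeros word.

\begin{defn}
A \emph{certificate system} for $\C$ on a finite set $\Gamma$ of LLR vectors is a Boolean circuit with inputs $\gamma\in\Gamma$ and a witness $w$, which accepts only if the all-zeros word is ML for $\gamma$. It is \emph{complete} if some witness is accepted whenever the all-zeros word is ML.
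\end{defn}

The consistent WMS fixed points of \cite{JP} and the dual solutions of the LP decoder are witnesses for certificate systems that are, in general, not complete.

\subsection{Minors and Configurations}

For a partition $\{1,\dots,n\}=T\cup I\cup P$, the code
\[
\{x_T:\ x\in\C,\ x_I=0\}
\]
is obtained by shortening on $I$ and puncturing on $P$. Any such code, up to the order of its coordinates, is a \emph{minor} of $\C$. If $h_1,\dots,h_n\in\F^{n-k}$ are the columns of a parity-check matrix, then $y\in\F^T$ belongs to the minor if and only if
\begin{equation}\label{eq:minor}
\sum_{i\in T}y_ih_i\in\spn\{h_i:i\in P\}.
\end{equation}
Puncturing therefore amounts to taking a quotient of the space of columns. The next definition keeps track of this while a minor is being built.

\begin{defn}
A \emph{configuration} of $\C$ is a triple $(P,X,U)$. Here $P$ and $X\neq\emptyset$ are sets of positions, which may overlap, and $U$ is a subspace of $\F^{n-k}/\spn\{h_i:i\in P\}$ that contains the image of $h_i$ for every $i\in X$. These images are the \emph{members} of the configuration, and they are counted with multiplicity. The \emph{dimension} of the configuration is $\dim U$.
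\end{defn}

We use two operations. To \emph{restrict}, replace $X$ by a nonempty subset and $U$ by a subspace containing the remaining members. To \emph{contract} a set of members, add their positions to $P$ and replace $U$ by its quotient by their span. Contraction leaves $X$ unchanged, and the contracted members become zero. In particular, the position of a nonzero member is never in $P$.

\begin{example}
Some assumption on the distance is needed to force large minors. The direct sum of $2^j$ simplex codes of dimension $j\geq2$ has dimension $k=j2^j$ and relative distance at least $1/k$. Each of its minors is a direct sum of codes of dimension at most $j$. It can be ML decoded in polynomial time, one summand at a time.
\end{example}

\subsection{Bias}

Let $U^*$ be the space of linear functionals on $U$. The \emph{bias} of $\chi\in U^*$ is
\[
b(\chi)\triangleq\E\,(-1)^{\chi(x)},
\]
where $x$ is a uniformly random member. A configuration is \emph{$\xi$-biased} if $|b(\chi)|\leq\xi$ for all $\chi\neq0$. When $\xi<1$, its members span $U$. After a contraction, the functionals are those that vanish on the contracted members, and their biases do not change. Hence, contraction preserves the property of being $\xi$-biased.

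For a subspace $W\subseteq U^*$, let $W^\perp\subseteq U$ be its common kernel. For a subspace $Y\subseteq U$, let $Y^\perp\subseteq U^*$ be the set of functionals that vanish on it. Orthogonality of characters gives
\begin{equation}\label{eq:orth}
\mathbf{1}\{x\in W^\perp\}=\frac{1}{|W|}\sum_{\psi\in W}(-1)^{\psi(x)}.
\end{equation}
Consequently, for independent uniform members $x_1,\dots,x_j$ and any $u\in U$,
\begin{equation}\label{eq:walk}
\Pr(x_1+\dots+x_j\in u+Y)=\frac{1}{|Y^\perp|}\sum_{\chi\in Y^\perp}(-1)^{\chi(u)}b(\chi)^j.
\end{equation}

\subsection{Additive Structure}

The only external input to Section \ref{sec:minors} is the following combination of two published theorems.

\begin{lem}\label{lem:add}
There is an absolute constant $C_0\geq1$ with the following property. Let $\kappa\geq2$, and let $\Lambda$ be a nonempty subset of a finite vector space over $\F$. Suppose that $\chi_1+\chi_2=\chi_3+\chi_4$ has at least $|\Lambda|^3/\kappa$ solutions in $\Lambda$. Then there is a subspace $W$ with $|W|\leq|\Lambda|$, one of whose cosets contains at least $\kappa^{-C_0}|\Lambda|$ elements of $\Lambda$.
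\end{lem}
\begin{IEEEproof}
See Appendix \ref{app:add}.
\end{IEEEproof}

\section{Universal Minors}\label{sec:minors}

In this section, we first find a configuration with polynomially small bias and polynomially large dimension. We then show that any code of the stated size can be realized inside it.

Set $c\triangleq1/(101(4C_0+2))$. Throughout the section, $\C$ has dimension $k$ and relative distance at least $\delta\triangleq k^{-c}$, and $k$ exceeds a sufficiently large absolute constant. Define
\[
\ell\triangleq\lfloor k^{1/4}\rfloor,\qquad L\triangleq\ell\log k,\qquad\epsilon\triangleq k^{-1/8},\qquad\tau\triangleq\frac{\delta}{64},\qquad K\triangleq\left(\frac{8}{\tau^4}\right)^{C_0}.
\]
Since $K/\tau^2$ is a constant multiple of $k^{1/101}$, we have
\begin{equation}\label{eq:params}
\epsilon\leq\frac{\tau^2}{2}\qquad\text{and}\qquad\frac{K}{\tau^2}\leq k^{1/100}.
\end{equation}

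\subsection{A Configuration with Small Bias}

The minimum distance is used only in the following lemma. It says that, after a random puncturing, almost all functionals have small bias.

\begin{lem}\label{lem:girth}
The code $\C$ has a configuration of dimension at most $4L/\delta$ in which the fraction of functionals with $|b(\chi)|\geq\epsilon$ is at most $2^{-L/4}$.
\end{lem}
\begin{IEEEproof}
See Appendix \ref{app:girth}.
\end{IEEEproof}

The remaining functionals may still be exponentially many, and we have to remove all of them except zero. For any configuration, write
\[
\Lambda^+\triangleq\{\chi\in U^*:|b(\chi)|\geq\epsilon\},\qquad\Lambda\triangleq\{\chi\in U^*:|b(\chi)|>\tau\}.
\]
Then $0\in\Lambda\subseteq\Lambda^+$. A contraction is more likely to preserve a functional of large positive bias than one of small bias. The next lemma uses this to make intermediate biases rare.

\begin{lem}\label{lem:gap}
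The code $\C$ has a configuration in which
\[
|\Lambda^+|\leq2|\Lambda|\qquad\text{and}\qquad|\Lambda^+|\leq2^{1-L/16}|U^*|.
\]
\end{lem}
\begin{IEEEproof}
Let $A=|\Lambda^+|/|U^*|$ and $M=|\Lambda^+\setminus\Lambda|/|U^*|$. We start from the configuration of Lemma \ref{lem:girth}, where $M\leq A\leq2^{-L/4}$.

Suppose that $A<2^{-L/16}$. Some member is nonzero, because otherwise every bias would be $1$. Contracting a nonzero member $x$ keeps exactly half of the functionals, namely those with $\chi(x)=0$. Thus, $A$ at most doubles. Now choose $x$ uniformly among the nonzero members. For $\chi\in\Lambda^+\setminus\Lambda$, we have
\[
\Pr(\chi(x)=0)\leq\frac{1+b(\chi)}{2}\leq\frac{1+\tau}{2},
\]
since excluding the zero members can only lower this probability. By averaging, some choice of $x$ multiplies $M$ by at most $1+\tau$. We contract that member.

Repeat this step until $A\geq2^{-L/16}$. Each step lowers the dimension by one, so there are at most $4L/\delta$ steps. At the end, $A<2^{1-L/16}$ and
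\[
M\leq2^{-L/4}(1+\tau)^{4L/\delta}\leq2^{-L/4}e^{L/16}\leq2^{-L/8}\leq\frac{A}{2}.
\]
These are the two claimed inequalities.
\end{IEEEproof}

This gap forces a large part of $\Lambda$ to lie in a coset of a subspace $W$. By keeping only members on which the functionals in $W$ are constant, we remove nearly all of the large biases at once.

\begin{lem}\label{lem:few}
The code $\C$ has a configuration of dimension at least $L/16-2$ in which at most $k^{1/7}$ functionals satisfy $|b(\chi)|>k^{-1/9}$.
\end{lem}
\begin{IEEEproof}
We start from the configuration of Lemma \ref{lem:gap}. Let $\sigma(\chi)=\sgn b(\chi)$ and
\[
f(x)=\frac{1}{|\Lambda|}\sum_{\chi\in\Lambda}\sigma(\chi)(-1)^{\chi(x)}.
\]
For a uniform member $x$, we have $\E f(x)>\tau$. Therefore,
\[
\tau^2\leq\E f(x)^2=\frac{1}{|\Lambda|^2}\sum_{\chi,\chi'\in\Lambda}\sigma(\chi)\sigma(\chi')\,b(\chi+\chi').
\]
Each term has absolute value at most $1$, and it has absolute value less than $\epsilon$ unless $\chi+\chi'\in\Lambda^+$. By (\ref{eq:params}), at least $\tau^2|\Lambda|^2/2$ pairs have their sum in $\Lambda^+$. By the Cauchy--Schwarz inequality, the number of solutions of $\chi_1+\chi_2=\chi_3+\chi_4$ in $\Lambda$ is at least
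\[
\frac{(\tau^2|\Lambda|^2/2)^2}{|\Lambda^+|}\geq\frac{\tau^4}{8}|\Lambda|^3.
\]
Lemma \ref{lem:add} now gives a subspace $W\subseteq U^*$ and a coset $\chi_0+W$ with
\begin{equation}\label{eq:W}
\frac{|\Lambda|}{K}\leq|\Lambda\cap(\chi_0+W)|\leq|W|\leq|\Lambda|.
\end{equation}

Next, we find many members on which $W$ is constant. For independent uniform members $x$ and $x'$, (\ref{eq:W}) and (\ref{eq:orth}) give
\begin{align*}
\frac{\tau^2}{K}&\leq\frac{1}{|W|}\sum_{\psi\in W}b(\chi_0+\psi)^2\\
&=\E\left[(-1)^{\chi_0(x+x')}\mathbf{1}\{x+x'\in W^\perp\}\right]\leq\Pr(x+x'\in W^\perp).
\end{align*}
Hence, there is a member $u$ such that the coset $u+W^\perp$ contains a fraction $\theta\geq\tau^2/K$ of the members. Restrict to the members in this coset and to the space $W^\perp+\spn\{u\}$, and then contract $u$. Since $|W|\leq2^{1-L/16}|U^*|$, the new configuration has dimension at least
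\[
\dim W^\perp-1\geq L/16-2.
\]

It remains to bound the new biases. A functional of the new configuration is a functional on $W^\perp+\spn\{u\}$ that vanishes at $u$, so it is determined by its values on $W^\perp$. Extend it to some $\chi\in U^*$. Distinct new functionals then give distinct cosets $\chi+W$. By (\ref{eq:orth}), the new bias equals
\[
\frac{1}{\theta}\,\E\left[(-1)^{\chi(x)}\mathbf{1}\{x+u\in W^\perp\}\right]=\frac{1}{\theta|W|}\sum_{\psi\in W}(-1)^{\psi(u)}b(\chi+\psi),
\]
where $x$ and $b$ refer to the old configuration. Its absolute value is at most
\begin{equation}\label{eq:newbias}
\frac{1}{\theta}\left(\epsilon+\frac{|\Lambda^+\cap(\chi+W)|}{|W|}\right).
\end{equation}
The number of cosets that contain more than $\epsilon|W|$ elements of $\Lambda^+$ is at most
\[
\frac{|\Lambda^+|}{\epsilon|W|}\leq\frac{2K}{\epsilon}\leq2k^{1/8+1/100}\leq k^{1/7}.
\]
For every other coset, (\ref{eq:newbias}) is at most $2\epsilon K/\tau^2\leq2k^{-1/8+1/100}\leq k^{-1/9}$.
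\end{IEEEproof}

There are now far fewer exceptional functionals than dimensions, so they can be removed individually.

\begin{thm}\label{thm:bias}
The code $\C$ has a $k^{-1/9}$-biased configuration of dimension $\lfloor k^{1/10}\rfloor$.
\end{thm}
\begin{IEEEproof}
Start from Lemma \ref{lem:few}, and call $\chi$ exceptional if $|b(\chi)|>k^{-1/9}$. Suppose that a nonzero exceptional $\chi$ exists. If $\chi(x)=1$ for some member $x$, then contracting $x$ removes $\chi$ and creates no new exceptional functional. Otherwise, all members lie in $\ker\chi$, and we restrict $U$ to this subspace. The functionals on $\ker\chi$ correspond to the pairs $\{\psi,\psi+\chi\}$, whose two elements have the same bias. Thus, the number of exceptional functionals is halved.

In either case, the dimension drops by one and the number of exceptional functionals decreases. After at most $k^{1/7}$ steps, the configuration is $k^{-1/9}$-biased, and its dimension is at least
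\[
L/16-2-k^{1/7}\geq k^{1/10}.
\]
Contracting nonzero members one at a time lowers the dimension to exactly $\lfloor k^{1/10}\rfloor$.
\end{IEEEproof}

\subsection{Prescribing Codewords}

By (\ref{eq:minor}), adding a codeword to a minor means bringing one vector $v$ into the span of the punctured columns. The following lemma does this cheaply, without creating any other relation among the columns that we intend to keep.

\begin{lem}\label{lem:capture}
Consider a $2^{-a}$-biased configuration of dimension $r$, where $a\geq32$ and $a+1\leq r\leq2^a$. Let $Y\subseteq U$ be a subspace of dimension at most $r/2$, and let $v\in Y$ be nonzero. Then there is a set of at most $4r/a$ members, none of which lies in $Y$, whose span meets $Y$ exactly in $\{0,v\}$.
\end{lem}
\begin{IEEEproof}
Let $\xi=2^{-a}$ and $q=2\lceil(r+1)/a\rceil$. The assumptions give
\[
2\leq q\leq\frac{4r}{a}\leq\frac r8,\qquad q\xi\leq\frac18,\qquad\xi^{q/2}\leq2^{-r-1}.
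\]
Draw independent uniform members $x_1,\dots,x_q$. For $Q\subseteq\{1,\dots,q\}$, write $x(Q)=\sum_{i\in Q}x_i$. By (\ref{eq:walk}),
\begin{equation}\label{eq:inY}
\Pr(x(Q)\in Y)\leq2^{-r/2}+\xi^{|Q|},
\end{equation}
and, for every $u\in U$,
\begin{equation}\label{eq:point}
\tfrac12\,2^{-r}\leq\Pr(x(Q)=u)\leq\tfrac32\,2^{-r}\qquad\text{if }|Q|\geq q/2.
\end{equation}

Let $G$ be the event that $x_1+\dots+x_q=v$. Let $B$ be the event that $x(Q)\in Y$ for some $Q$ with $1\leq|Q|\leq q/2$. For each such $Q$, condition on the members indexed by $Q$ and apply (\ref{eq:point}) to the complement of $Q$. Together with (\ref{eq:inY}), this gives
\begin{align*}
\Pr(G\cap B)&\leq\tfrac32\,2^{-r}\sum_{j=1}^{q/2}\binom qj\left(2^{-r/2}+\xi^j\right)\\
&\leq\tfrac32\,2^{-r}\left(2^{-3r/8}+e^{1/8}-1\right)<\tfrac12\,2^{-r}\leq\Pr(G).
\end{align*}
Thus, some outcome lies in $G$ but not in $B$.

For this outcome, the total sum belongs to $Y$, so $x(Q)\in Y$ if and only if the complementary sum belongs to $Y$. Hence, no nonempty proper subset has its sum in $Y$. In particular, no $x_i$ lies in $Y$, and the span of $x_1,\dots,x_q$ meets $Y$ exactly in $\{0,v\}$.
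\end{IEEEproof}

We can now prove the main result.

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $k_0$ with the following property. Let $\C$ be a binary linear code of dimension $k\geq k_0$ and relative distance at least $k^{-c}$. Then every binary linear code $\D$ of length at most $k^{1/20}$ and dimension at most $(\log k)^2/2000$ is a minor of $\C$.
\end{thm}
\begin{IEEEproof}
Take the configuration of Theorem \ref{thm:bias}, and let $a=(\log k)/9$ and $r_0=\lfloor k^{1/10}\rfloor\leq2^a$. Its members span $U$, so we can choose a set $T$ of positions whose members are linearly independent and whose size is the length of $\D$. These members are nonzero, so $T\cap P=\emptyset$. Regard $\D$ as a subspace of $\F^T$ with basis $g_1,\dots,g_m$.

At each stage, let $\phi:\F^T\to U$ map $y$ to the image of $\sum_{i\in T}y_ih_i$ in the current configuration. We construct, for $j=0,\dots,m$, a $2^{-a}$-biased configuration of dimension $r_j$ such that
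\[
T\cap P=\emptyset,\qquad\ker\phi=\spn\{g_1,\dots,g_j\},\qquad r_0(1-4/a)^j\leq r_j\leq r_0.
\]
These conditions hold for $j=0$. Suppose that they hold for some $j<m$. Since $1-z\geq2^{-2z}$ for $0\leq z\leq\frac12$,
\[
r_j\geq r_0\,2^{-8m/a}\geq r_0\,k^{-0.036}\geq\max\{2k^{1/20},\,a+1\}.
\]
Lemma \ref{lem:capture} therefore applies with $Y=\phi(\F^T)$ and $v=\phi(g_{j+1})\neq0$. Contract the members that it provides. None of them lies in $Y$, so none has its position in $T$. The new kernel is $\phi^{-1}(\{0,v\})=\spn\{g_1,\dots,g_{j+1}\}$. The dimension drops by at most $4r_j/a$, and the bias bound is preserved. This completes the induction.

After $m$ steps, $\ker\phi=\D$. Puncture $\C$ on $P$ and shorten it on all positions outside $T\cup P$. By (\ref{eq:minor}), the resulting minor is $\D$.
\end{IEEEproof}

\begin{rem}
Each prescribed codeword uses an $O(1/\log k)$ fraction of the remaining dimension, and that dimension can be halved $\Omega(\log k)$ times. This accounts for the bound of order $\log^2k$. It is essential that the bias bound survives every contraction, because the contracted members are chosen adaptively.
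\end{rem}

\begin{rem}
Suppose that a class of binary linear codes is closed under minors and omits some code. By Theorem \ref{thm:main}, every code in the class with large dimension $k$ has relative distance less than $k^{-c}$. This is a quantitative form of the binary case of \cite{NvZ}, and its proof does not use matroid structure theory.
\end{rem}

\section{Impossibility of Efficient Exact ML Decoding}\label{sec:dec}

In this section, $\C$ is any code that satisfies the hypotheses of Theorem \ref{thm:main}, with $k_0$ increased if necessary. We write
\[
m\triangleq\left\lfloor\frac{(\log k)^2}{2000}\right\rfloor.
\]

\subsection{LP Decoding}

An LP decoder minimizes $\langle\gamma,x\rangle$ over the points $(x,z)$ of a polyhedron that does not depend on $\gamma$, where $z$ is a vector of auxiliary variables. We call it \emph{exact} if its optimal value equals $\min_{x\in\C}\langle\gamma,x\rangle$ for every $\gamma\in\mathbb{R}^n$. This model includes redundant parity checks and all lift-and-project LP hierarchies.

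We use the following theorem of Kaibel and Weltge \cite{KW}, which sharpens a result of Fiorini \emph{et al.} \cite{Fiorini}. Any polyhedron that maps affinely onto
\[
\mathrm{COR}(m)\triangleq\conv\{uu^{\mathsf T}:u\in\{0,1\}^m\}
\]
needs at least $(3/2)^m$ inequalities, however many equations are allowed.

\begin{thm}\label{thm:lp}
Every exact LP decoder for $\C$ has at least $(3/2)^m=k^{\Omega(\log k)}$ inequalities.
\end{thm}
\begin{IEEEproof}
The projection of the feasible polyhedron onto $x$ is closed and convex. It has the same minimum as $\conv(\C)$ in every direction, so it equals $\conv(\C)$.

Let $\D$ be the code that encodes $u\in\F^m$ by the bits $u_i$ and $u_i\oplus u_j$ for $i<j$. Its length is at most $m^2\leq k^{1/20}$. By Theorem \ref{thm:main}, $\D$ is a minor of $\C$ for some partition $T\cup I\cup P$. Since $\conv(\C)\subseteq[0,1]^n$, the equations $x_I=0$ define the face spanned by the codewords that vanish on $I$. This face projects onto $\conv(\D)$. The identity
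\[
u_iu_j=\frac{u_i+u_j-(u_i\oplus u_j)}{2}
\]
maps $\conv(\D)$ affinely onto $\mathrm{COR}(m)$. No inequality has been added, so the bound follows from \cite{KW}.
\end{IEEEproof}

Thus, for any smaller relaxation of $\conv(\C)$, there is an LLR vector for which some feasible point has strictly lower cost than every codeword.

\subsection{General Decoders and Certificates}

We now allow arbitrary computation. Boolean circuits are a convenient model because they may depend on the code in any way. Only four LLR values are needed, so let $\Gamma=\{-1,0,1,k\}^n$, with each entry encoded by two bits. A 3-CNF formula on $t$ variables is specified by indicating which of the $8t^3$ ordered triples of literals are its clauses.

\begin{thm}\label{thm:circuit}
Let $t=m-1$.
\begin{enumerate}
\item If a circuit with $s$ gates returns an ML codeword of $\C$ for every $\gamma\in\Gamma$, then satisfiability of 3-CNF formulas on $t$ variables is decided by a circuit with $s+t^{O(1)}$ gates.
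\item If $\C$ has a complete certificate system on $\Gamma$ with $s$ gates, then unsatisfiability of these formulas is recognized by a nondeterministic circuit with $s+t^{O(1)}$ gates.
\end{enumerate}
\end{thm}
\begin{IEEEproof}
For $u=(u_0,\dots,u_t)\in\F^{t+1}$ and $S\subseteq\{0,\dots,t\}$, let $u_S$ be the parity of the bits indexed by $S$. Let $\D$ be the code that encodes $u$ by $256t^3$ copies of $u_S$ for each $S$ with $1\leq|S|\leq4$. It has dimension $m$ and length $O(t^7)\leq k^{1/20}$. By Theorem \ref{thm:main}, it is a minor of $\C$ for some partition $T\cup I\cup P$. This partition does not depend on the formula, and we build it into the circuit.

Given a formula, let $V(u)$ be the number of clauses violated by $(u_1,\dots,u_t)$, and define
\[
F(u)=u_0\,(2V(u)-1).
\]
Then $F(0)=0$, and $F$ takes a negative value if and only if the formula is satisfiable. Also, $|F|\leq16t^3$, and $F$ is a sum of integer-valued functions of at most four bits each. Its expansion $F(u)=\sum_S\hat F(S)(-1)^{u_S}$ therefore involves only sets with $|S|\leq4$, and each coefficient is a multiple of $1/16$. Using $(-1)^{u_S}=1-2u_S$ and $F(0)=0$, we obtain
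\[
8F(u)=\sum_{1\leq|S|\leq4}w_Su_S,\qquad w_S=-16\hat F(S).
\]
Each $w_S$ is an integer with $|w_S|\leq256t^3$.

Assign the LLR $\sgn(w_S)$ to $|w_S|$ of the copies of $u_S$ in $T$, and assign $0$ to the other copies. Assign $0$ to the positions in $P$ and $k$ to the positions in $I$. The LLRs on $T$ are computed from the formula by $t^{O(1)}$ gates, and the rest are constants.

A codeword with $x_I\neq0$ has cost at least $k-|T|>0$, so it is not ML. A codeword with $x_I=0$ has cost $8F(u)$, where $x_T$ encodes $u$, and every $u$ occurs. Hence, the ML cost is negative if the formula is satisfiable and zero otherwise.

For the first claim, run the decoder and evaluate the cost of its output on $T$, which takes $t^{O(1)}$ further gates. For the second claim, note that the all-zeros word is ML exactly when the formula is unsatisfiable.
\end{IEEEproof}

We use the non-uniform version of the exponential-time hypothesis \cite{IP} in the following form. There is an $\alpha>0$ such that, for all large $t$, every circuit deciding satisfiability of 3-CNF formulas on $t$ variables has at least $2^{\alpha t}$ gates.

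\begin{cor}\label{cor:good}
Consider any asymptotically good family of binary linear codes. Every exact LP decoder for its codes of length $n$ has $n^{\Omega(\log n)}$ inequalities. Under the non-uniform exponential-time hypothesis, every soft-decision ML decoding circuit for these codes has $n^{\Omega(\log n)}$ gates.
\end{cor}
\begin{IEEEproof}
For large $n$, the hypotheses of Theorem \ref{thm:main} hold and $m=\Theta(\log^2n)$. Apply Theorems \ref{thm:lp} and \ref{thm:circuit}.
\end{IEEEproof}

\begin{rem}
A much weaker assumption already excludes polynomial time. Suppose that consecutive lengths in the family are polynomially related, so that $t$ variables can be handled at a length $n=2^{O(\sqrt t)}$. By Theorem \ref{thm:circuit}, a polynomial-time ML decoder would give circuits of size $2^{O(\sqrt t)}$ for 3-CNF satisfiability. This holds even if the decoder uses a polynomial-size table obtained by unlimited preprocessing of the code. Likewise, complete certificate systems of polynomial size would give nondeterministic circuits of size $2^{O(\sqrt t)}$ for unsatisfiability.
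\end{rem}

\begin{example}
Fix $3\leq d_v<d_c$. A random $(d_v,d_c)$-regular LDPC code has rate at least $1-d_v/d_c$ and, with probability tending to one, linear minimum distance \cite{Gallager}. Corollary \ref{cor:good} applies to every such code. No polynomial-size strengthening of its LP decoder is exact. Under the stated hypothesis, no choice of weights, schedule or post-processing turns WMS decoding into an exact ML decoder that uses polynomially many bit operations. In contrast, $d_v=2$ gives cycle codes, for which ML decoding reduces to weighted matching \cite{Kashyap}.
\end{example}

\section{Conclusions and Future Work}\label{sec:concl}

We have shown that large dimension and relative distance at least $k^{-c}$ force a binary linear code to contain every code of dimension $(\log k)^2/2000$ and length $k^{1/20}$. Exact soft-decision ML decoding is therefore of superpolynomial complexity for every asymptotically good family. This holds unconditionally for LP decoders, and under the non-uniform exponential-time hypothesis for all decoders. The partial nature of the ML certificates for WMS and LP decoding thus reflects a property shared by all good binary linear codes.

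Several questions remain. The main one is whether $\log^2k$ can be replaced by a power of $k$, which would give NP-hardness under non-uniform reductions for every good family with polynomially related lengths. Our reduction also relies on erased and highly reliable positions, so it does not cover hard-decision decoding on the binary symmetric channel. Finally, the exponent $c$ is small because of the losses in Lemma \ref{lem:add}. It would be interesting to know whether positive rate and minimum distance $n^{\alpha}$, for any fixed $\alpha>0$, already force superpolynomial complexity.

\appendices

\section{Proof of Lemma \ref{lem:add}}\label{app:add}

\begin{IEEEproof}
The Balog--Szemer\'edi--Gowers theorem \cite{Gowers}, \cite[Sec.~2.5]{TV} states that, under the hypothesis of the lemma, there is a subset $\Lambda'\subseteq\Lambda$ with
\[
|\Lambda'|\geq\kappa^{-C_1}|\Lambda|\qquad\text{and}\qquad|\Lambda'+\Lambda'|\leq\kappa^{C_1}|\Lambda'|,
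\]
where $C_1$ is an absolute constant. The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT} states that a nonempty set $A\subseteq\F^r$ with $|A+A|\leq J|A|$ is covered by at most $2J^{12}$ cosets of a subspace of size at most $|A|$.

Apply the second theorem to $A=\Lambda'$ with $J=\kappa^{C_1}$. The resulting subspace $W$ has $|W|\leq|\Lambda|$, and one of its cosets contains at least
\[
\frac{|\Lambda'|}{2\kappa^{12C_1}}\geq\kappa^{-13C_1-1}|\Lambda|
\]
elements of $\Lambda$. Thus, we may take $C_0=13C_1+1$.
\end{IEEEproof}

\section{Proof of Lemma \ref{lem:girth}}\label{app:girth}

\begin{IEEEproof}
Reorder the positions and take the parity-check matrix in systematic form, so that $h_{k+1},\dots,h_n$ are the unit vectors. Let $Q\subseteq\{1,\dots,k\}$ be nonempty with $|Q|\leq2\ell$. The codeword whose information part is the indicator of $Q$ has parity part $\sum_{i\in Q}h_i$. Since $\delta n\geq k^{1-c}\geq4\ell$, this vector has weight at least
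\[
\delta n-2\ell\geq\frac{\delta n}{2}.
\]

We use a Gilbert--Varshamov type union bound. Draw $\lfloor4L/\delta\rfloor$ rows independently and uniformly. The probability that $\sum_{i\in Q}h_i$ vanishes on all of them is at most
\[
(1-\delta/2)^{\lfloor4L/\delta\rfloor}\leq e^{1/2-2L}.
\]
There are at most $k^{2\ell}=4^L$ choices of $Q$, and $4^Le^{1/2-2L}<1$. Hence, we can fix the rows so that none of these sums vanishes on all of them.

Let $P$ be the set of parity positions whose rows were not drawn, let $X=\{1,\dots,k\}$, and let $U$ be the whole quotient space. Taking this quotient is the same as projecting onto the drawn rows. Thus, $\dim U\leq4L/\delta$, and any $2\ell$ members with distinct positions are linearly independent.

Now draw $2\ell$ members independently and uniformly. Their sum is zero only if every position is drawn an even number of times. In that case, the draws can be split into $\ell$ pairs with equal positions. There are at most $(2\ell)^\ell$ pairings, and each occurs with probability $k^{-\ell}$. Applying (\ref{eq:walk}) with $Y=\{0\}$ and $u=0$ gives
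\[
\frac{1}{|U^*|}\sum_{\chi\in U^*}b(\chi)^{2\ell}\leq\left(\frac{2\ell}{k}\right)^{\ell}\leq k^{-\ell/2}=2^{-L/2}.
\]
By Markov's inequality, the fraction of functionals with $|b(\chi)|\geq\epsilon$ is at most $\epsilon^{-2\ell}2^{-L/2}=2^{-L/4}$.
\end{IEEEproof}

\end{document}
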